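\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,tabularx}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoreme}{Theorem}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Hr}{\mathbf{H}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\Sp}{\partial\mathbf{H}^{n+1}}
\newcommand{\Con}{\mathcal{C}}
\newcommand{\tCon}{\widetilde{\mathcal{C}}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Haar}{\operatorname{Haar}}
\newcommand{\eps}{\varepsilon}

\title{Moore's ergodicity theorem for hyperbolic manifolds of infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be any Zariski-dense discrete subgroup of $G=\SO^o(1,n+1)$ and $L$ any non-elementary closed subgroup. We prove that the Haar measure on $\Gamma\backslash G$ is totally dissipative for $L$ when $\delta_\Gamma+\delta_L\le n$, and that when $\delta_\Gamma+\delta_L>n$ its conservative part has positive measure and is a single ergodic component.
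\end{abstract}

\section{Introduction}
\subsection{Notations}

Throughout, $n\ge1$ and $G=\SO^o(1,n+1)$. This group acts by isometries on the upper half-space $\Hr^{n+1}$ and by M\"obius maps on $\Sp=\R^n\cup\{\infty\}$. The \emph{pole} of $g\in G$ is the point $g^{-1}\infty$. We write $n_a$ for the translation by $a\in\R^n$, and $MA=\R_+^*\times\SO(n)$ for the group of linear maps in $G$. When $x$ and $gx$ are finite, the derivative $g'(x)$ belongs to $MA$. We give $MA$ a bi-invariant Riemannian metric and a Haar measure $\mathrm d\Phi$, and put $q=\dim MA$, so that $\dim G=2n+q$.

A closed subgroup $L$ of $G$ is \emph{non-elementary} if it has no finite orbit in $\Hr^{n+1}\cup\Sp$. Its limit set is denoted by $\Lambda_L$, and its critical exponent is
\[ \delta_L=\limsup_{R\to\infty}\frac1R\log\operatorname{vol}\{p\in B(o,R)\ ;\ d(p,Lo)\le1\}\in(0,n], \]
where $o\in\Hr^{n+1}$ is any base point. For a discrete group this is the usual exponent, and for $L=\SO^o(1,k)$ it is $k-1$. Our only hypotheses are that
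\begin{center}
\textbf{$\Gamma$ is discrete and Zariski-dense; $L$ is closed and non-elementary.}
\end{center}
Zariski density will be used in the following form: $\Gamma$ is non-elementary and $\Lambda_\Gamma$ lies in no hypersphere of $\Sp$. (For $n=1$, a hypersphere is a pair of points.)

The group $L$ acts on the right on $\Gamma\backslash G$ and preserves the Haar measure. The \emph{conservative part} is the Borel set
\[ \Con=\{x\in\Gamma\backslash G\ ;\ \text{the map } L\to\Gamma\backslash G,\ l\mapsto xl,\text{ is not proper}\}, \]
and the action is \emph{totally dissipative} if $\Con$ is a null set.

Put $|g|=d(o,go)$. For the spherical metric seen from $o$, the map $g$ is $e^{|g|}$-bilipschitz on $\Sp$. Let $(\xi_t)_{t\ge0}$ be the geodesic ray from $o$ to $\xi\in\Sp$. The \emph{shadow} $O_R(g)$ is the set of those $\xi$ for which this ray comes within $R$ of $go$. The signs $\lesssim$ and $\asymp$ stand for inequality and equality up to multiplicative constants. The following facts are classical \cite{Sul79}.

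\begin{lemma}\label{lem.shadow}
\begin{enumerate}
\item For fixed $R$, the spherical diameter of $O_R(g)$ is $\lesssim e^{-|g|}$, and so is the spherical derivative of $g$ on $g^{-1}O_R(g)$.
\item The complement of $g^{-1}O_R(g)$ is empty or is a ball centred in the direction of $g^{-1}o$. Its radius tends to $0$ as $R\to\infty$, uniformly in $g$.
\end{enumerate}
\end{lemma}

\subsection{Background}

In finite volume, the ergodic subgroups have been known since 1966.

\begin{theoreme}[Moore, \cite{Moore}]
In a unitary representation of $G$, a vector fixed by a non-compact closed subgroup is fixed by $G$. In particular, if $\Gamma$ is a lattice, every non-compact closed subgroup is ergodic on $\Gamma\backslash G$.
\end{theoreme}

In infinite volume this says nothing about invariant sets of infinite measure, and the conclusion about ergodicity is false. The problem is then to decide which subgroups have a conservative part, and whether they are ergodic on it. For the geodesic flow and for horospheres, the question is treated for arbitrary discrete groups in Sullivan's work \cite{Sul81}. For smaller unipotent groups, and with the Burger--Roblin measure in place of the Haar measure, a threshold in terms of $\delta_\Gamma$ was found by Mohammadi--Oh \cite{MO} and extended by Maucourant--Schapira \cite{MS}. Dufloux \cite{Duf} proved recurrence at that threshold for convex-cocompact groups.

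All these acting groups are elementary. Among the non-elementary ones, the most studied is $\SO^o(1,k)$, whose orbits are geodesic $k$-planes; see \cite{MMO} for their closures. The closest result on the Haar measure that we know of is the following, which we give in the form used in \cite{Oh}.

\begin{theoreme}[Miller, \cite{Miller}, Proposition 4.11]
Let $\Gamma\backslash\Hr^{n+1}$ be convex-cocompact of infinite volume, with a convex core that has non-empty interior and totally geodesic boundary. For $2\le k\le n$, the group $\SO^o(1,k)$ is ergodic on the set of frames whose $k$-plane meets the interior of the core.
\end{theoreme}

We solve the problem for every Zariski-dense discrete $\Gamma$ and every non-elementary closed $L$.

\begin{theoreme}
Let $\Gamma$ be a Zariski-dense discrete subgroup of $G$ and $L$ a non-elementary closed subgroup of $G$.
\begin{enumerate}
\item If $\delta_\Gamma+\delta_L\le n$, the action of $L$ on $\Gamma\backslash G$ is totally dissipative.
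\item If $\delta_\Gamma+\delta_L>n$, the set $\Con$ has positive Haar measure and $L$ is ergodic on $\Con$.
\end{enumerate}
\end{theoreme}

The group $\Gamma$ may be infinitely generated or of convergence type, and $L$ may itself be a thin discrete group. Of the three regimes, $\delta_\Gamma+\delta_L<n$ is an easy application of the Borel--Cantelli lemma. The work lies in the case of equality, and in proving that \emph{all} of $\Con$ is one ergodic component.

Neither hypothesis can be dropped. The frame flow of a lattice is ergodic, although the exponents add up to $n$. If $n=2$, $L=\SO^o(1,2)$ and $\Gamma$ is a cocompact lattice of $L$, the exponents again add up to $n$. Here $\Con$ contains the open set where the two limit circles cross, and their angle is a non-constant invariant function.

The table describes $\Con$ in three situations; the last two rows are derived in Section \ref{sec.cor}.
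\begin{center}
\begin{tabularx}{\textwidth}{|X|l|X|}
\hline
 & $\delta_\Gamma+\delta_L\le n$ & $\delta_\Gamma+\delta_L>n$\\ \hline
General case & null & positive measure, ergodic\\ \hline
$\Gamma$, $L$ convex-cocompact & null & ergodic, and equal to \newline $\{\Gamma g\ ;\ \Lambda_\Gamma\cap g\Lambda_L\ne\emptyset\}$\\ \hline
$\Gamma$ normal in a lattice & null & full measure, ergodic\\ \hline
\end{tabularx}
\end{center}

Here is an outline of the proof. Returns of $\Gamma gL$ to a compact set correspond to near-intersections of $\Lambda_\Gamma$ with $g\Lambda_L$. When $g$ is the similarity $y\mapsto a+\Phi y$, they are governed by the projections
\[ \pi_\Phi:\R^n\times\R^n\to\R^n,\qquad \pi_\Phi(x,y)=x-\Phi y. \]
In the case of equality, we consider the pairs of rays that return to compact sets, modulo $\Gamma$ and modulo $L$, at the same times. They form a purely unrectifiable set of $\sigma$-finite $n$-dimensional measure. By the Besicovitch--Federer theorem almost all its projections are null, and this excludes returns. The technique of obtaining singular projections at a critical exponent from tangent measures and Besicovitch--Federer is taken from \cite{Duf}.

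Above the threshold, we choose large Schottky semigroups in $\Gamma$ and $L$. A Hopf argument shows that an invariant set $\Omega$, or else its complement, contains almost every $g$ that matches a typical point of one attractor with a typical point of the other. To reach the rest of $\Con$ we prove that \emph{every} projection of the product of the attractors carries an absolutely continuous image measure. For this we combine a form of Dolgopyat's argument \cite{Dol,SW} with the $L^1$ method of Jin--Sahlsten \cite{JS} and Algom--Rodriguez Hertz--Wang \cite{ARW}. It follows that $\Omega$ has positive upper density at every point of $\Con$, and the Lebesgue density theorem concludes.

\section{Proof of the main theorem}
\subsection{Preliminary setup}

Let $Y$ be the smallest totally geodesic subspace whose boundary contains $\Lambda_L$. The group $L$ acts on $Y$ with compact kernel. Its image $\bar L$ is closed, fixes no point at infinity and preserves no smaller subspace, so it is either discrete or contains the identity component of $\operatorname{Isom}(Y)$ (\cite{CG}, Section 4.4). In the second case we replace $L$ by the preimage of a cocompact lattice. This changes neither $\delta_L$ nor $\Con$, and ergodicity of the subgroup implies that of $L$.

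We therefore assume that $\bar L$ is discrete, and we take $o\in Y$. When we count elements of $L$ or sum over them, we keep one representative of each element of $\bar L$.

The lift $\tCon\subset G$ of $\Con$ is the set of all $g$ such that $\gamma_k^{-1}gl_k$ is bounded for some $\gamma_k\in\Gamma$ and some $l_k\to\infty$ in $L$. A subset of $G$ is called \emph{invariant} if it is preserved by all the maps $g\mapsto\gamma^{-1}gl$. As usual, ergodicity may be tested on strictly invariant Borel sets.

For $W>0$, consider the series
\[ \Sigma(W)=\sum e^{-n|\gamma|},\qquad\text{over all }(\gamma,l)\in\Gamma\times L\text{ with }\big||\gamma|-|l|\big|\le W. \]
Conjugating either group, or moving $o$, changes $|\gamma|$ and $|l|$ by bounded amounts. So it has no effect on whether all these series converge.

\begin{lemma}\label{lem.BC}
If $\Sigma(W)<\infty$ for every $W$, then $\Con$ is null. This is the case when $\delta_\Gamma+\delta_L<n$.
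\end{lemma}
\begin{proof}
Fix $R$. The set of all $g$ with $|g|\le R$ and $d(\gamma o,glo)\le R$ is empty unless $\big||\gamma|-|l|\big|\le2R$. Its Haar measure is $\lesssim e^{-n|l|}$, because for fixed $g$ the rotations $k$ about $o$ with $d(g^{-1}\gamma o,klo)\le R$ have probability $\lesssim e^{-n|l|}$. By the Borel--Cantelli lemma, almost every $g$ belongs to finitely many of these sets. The last assertion follows from the definition of the exponents.
\end{proof}

\subsection{Unrectifiability of the joint conical set}\label{sec.unrect}

In this subsection we assume that $\delta_\Gamma+\delta_L=n$ and that $\Sigma(W)=\infty$ for some $W$.

Let $\mu_1$ and $\mu_2$ be Patterson--Sullivan probability measures at $o$ for $\Gamma$ and $\bar L$ \cite{Sul79}. Their supports are $\Lambda_\Gamma$ and $\Lambda_L$. One has $\mu_1(\gamma A)=\int_A|\gamma'|^{\delta_\Gamma}\,\mathrm d\mu_1$, with the spherical derivative, and likewise for $\mu_2$. Hence $\mu=\mu_1\times\mu_2$ satisfies
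\begin{equation}\label{eq.conf}
\mu(wA)\ge e^{-\delta_\Gamma|\gamma|-\delta_L|l|}\mu(A),\qquad w=(\gamma,l)\in\Gamma\times L.
\end{equation}
Put $O_R(w)=O_R(\gamma)\times O_R(l)$ and
\[ T_R(\xi,\eta)=\{t\ge0\ ;\ d(\xi_t,\Gamma o)\le R,\ d(\eta_t,Lo)\le R\}. \]
The \emph{joint conical set} $E$ consists of the pairs $(\xi,\eta)$ for which some $T_R(\xi,\eta)$ is unbounded. It is a Borel set. It is preserved by $\Gamma\times L$, because the distance between two asymptotic rays does not increase. Let $\mu_E$ be the restriction of $\mu$ to $E$.

The next lemma is of Hopf--Tsuji--Sullivan type; compare \cite{BLLO}.

\begin{lemma}\label{lem.mass}
For every large enough $R$ and all $w=(\gamma,l)$,
\[ \mu_E(O_R(w))\gtrsim e^{-\delta_\Gamma|\gamma|-\delta_L|l|}. \]
\end{lemma}
\begin{proof}
We first show that $\mu(E)>0$. Neither $\mu_i$ is a Dirac mass, so by Lemma \ref{lem.shadow} there are $R,c>0$ with $\mu(w^{-1}O_R(w))\ge2c$ for all $w$. Suppose that $\mu(E)=0$. Then for some $t_0$ the set
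\[ A=\{z\ ;\ T_{4R+2W}(z)\subset[0,t_0]\} \]
has measure at least $1-c$. For each $w$ occurring in $\Sigma(W)$, put $A_w=O_R(w)\cap wA$. By \eqref{eq.conf}, $\mu(A_w)\gtrsim e^{-n|\gamma|}$.

Let $z=(\xi,\eta)\in A_{w_1}\cap A_{w_2}$, with $t_i=|\gamma_i|$ and $t_1\le t_2$. Then $d(\xi_{t_i},\gamma_io)\le2R$ and $d(\eta_{t_i},l_io)\le2R+W$. At time $t_2-t_1$, the ray from $\gamma_1o$ to $\xi$ is thus within $4R$ of $\gamma_2o$, and the ray from $l_1o$ to $\eta$ is within $4R+2W$ of $l_2o$. As $w_1^{-1}z\in A$, we get $t_2-t_1\le t_0$. So $d(\gamma_1o,\gamma_2o)$ and $d(l_1o,l_2o)$ are bounded. By discreteness the sets $A_w$ have bounded overlap, and $\Sigma(W)<\infty$, a contradiction.

Next, the marginals of $\mu_E$ have no atoms. Indeed, if $(\xi,\eta)\in E$, the derivatives $|(\gamma^{-1})'(\xi)|$ are unbounded, so an atom of $\mu_1$ at $\xi$ would produce atoms of arbitrarily large mass; the same goes for $\eta$. By Lemma \ref{lem.shadow}, for $R$ large we have $\mu_E(w^{-1}O_R(w))\ge\mu(E)/2$ for all $w$. Now apply \eqref{eq.conf} and the invariance of $E$.
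\end{proof}

In particular $\mu_E$ is carried by $E'=E\cap(\R^n\times\R^n)$. We write $\mathcal H^n$ for the $n$-dimensional Hausdorff measure. A set is \emph{purely $n$-unrectifiable} if it meets every Lipschitz image of $\R^n$ in an $\mathcal H^n$-null set.

\begin{proposition}\label{prop.unrect}
The set $E'$ is a countable union of Borel sets of finite $\mathcal H^n$-measure, and it is purely $n$-unrectifiable.
\end{proposition}
\begin{proof}
Let $z\in E'$, with $R$ large and $T_R(z)$ unbounded. Each large $t\in T_R(z)$ gives a set $O_R(w)$ that contains $z$, has diameter $\lesssim e^{-t}$, and has mass $\gtrsim e^{-nt}$. So $\limsup_{r\to0}r^{-n}\mu(B(z,r))>0$. The first assertion follows from the density comparison theorem (\cite{Mattila}, Theorem 6.9).

Suppose that $E'$ contains a rectifiable Borel set $F$ with $0<\mathcal H^n(F)<\infty$. Write $\mu=\varphi\,\mathcal H^n|_F+\mu_s$, with $\mu_s$ singular to $\mathcal H^n|_F$. Almost every point $z=(\xi,\eta)$ of $F$ is a Lebesgue point of $\varphi$, satisfies $\mu_s(B(z,r))=o(r^n)$, and is a point where $F$ has an approximate tangent $n$-plane $V$. Fix such a point. As $r\to0$,
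\begin{equation}\label{eq.flat}
r^{-n}\mu(z+r\,\cdot\,)\longrightarrow\varphi(z)\,\mathcal H^n|_V\quad\text{weakly.}
\end{equation}

Choose $t_k\to\infty$ in $T_R(z)$, and $\gamma_k\in\Gamma$ with $d(\xi_{t_k},\gamma_ko)\le R$. The similarities $\sigma_k(x)=e^{t_k}(x-\xi)$ send $\xi_{t_k}$ into a bounded part of $\Hr^{n+1}$. Along a subsequence, $\sigma_k\gamma_k$ therefore converges to some $h_1\in G$. Let $U_1\subset\R^n$ be an open set meeting $h_1\Lambda_\Gamma$. There is an open set $U$ meeting $\Lambda_\Gamma$ with $\gamma_kU\subset\sigma_k^{-1}U_1$ for large $k$, and so
\[ \mu_1(\xi+e^{-t_k}U_1)\ge e^{-\delta_\Gamma(t_k+R)}\mu_1(U)\gtrsim e^{-\delta_\Gamma t_k}. \]
The same argument for $L$, at the same times, gives an element $h_2$. Since $\delta_\Gamma+\delta_L=n$, comparison with \eqref{eq.flat} shows that
\[ (h_1\Lambda_\Gamma\cap\R^n)\times(h_2\Lambda_L\cap\R^n)\subset V. \]
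The first factor spans $\R^n$ affinely, by Zariski density, and the second has more than one point. So $\dim V\ge n+1$, which is absurd.
\end{proof}

\subsection{Dissipativity in the case of equality}

We use the following case of the Besicovitch--Federer theorem for transversal families.

\begin{theoreme}[Hovila--J\"arvenp\"a\"a--J\"arvenp\"a\"a--Ledrappier, \cite{HJJL}]
Let $P_\theta:\R^N\to\R^n$ be linear maps depending smoothly on a parameter $\theta$ in a manifold. Assume that $\theta\mapsto P_\theta z$ is a submersion wherever $P_\theta z=0$ and $z\ne0$. If $F\subset\R^N$ is a purely $n$-unrectifiable Borel set with $\mathcal H^n(F)<\infty$, then $P_\theta F$ is Lebesgue-null for almost every $\theta$.
\end{theoreme}

(The uniform bounds required in \cite{HJJL} hold locally in $\theta$, by compactness of the unit sphere.) The family $(\pi_\Phi)_{\Phi\in MA}$ qualifies: if $x=\Phi y$ and $(x,y)\ne0$, then $y\ne0$, and $MA$ has an open orbit through $y$.

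\begin{proposition}\label{prop.crit}
If $\delta_\Gamma+\delta_L=n$, then $\Con$ is null.
\end{proposition}
\begin{proof}
By Lemma \ref{lem.BC} we may assume that some $\Sigma(W)$ diverges. In the definition of $\tCon$ we may require that $\gamma_ko$ converges to a point $\xi\in\Sp$. Let $\tCon_0$ be the Borel set of all $g$ for which this can be done with $\xi\ne\infty$. It is enough to show that $\tCon_0$ is null, since after conjugating $\Gamma$ any other point can play the role of $\infty$.

By Fubini's theorem it suffices to prove, for each $g_0\in G$, that $\sigma g_0\notin\tCon_0$ for almost every similarity $\sigma$. Replacing $L$ by $g_0Lg_0^{-1}$, and moving $o$ accordingly, we may take $g_0=e$. We apply Section \ref{sec.unrect} to this pair of groups.

By Proposition \ref{prop.unrect} and the theorem above, $(\pi_\Phi)_*\mu_E$ is singular for almost every $\Phi$. For such a $\Phi$ and almost every $a\in\R^n$,
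\begin{equation}\label{eq.sing}
(\pi_\Phi)_*\mu_E(B(a,r))=o(r^n)\qquad(r\to0).
\end{equation}
Now suppose that $\sigma:y\mapsto a+\Phi y$ belongs to $\tCon_0$, so that $d(\gamma_ko,\sigma l_ko)$ is bounded and $\gamma_ko\to\xi\in\R^n$. Take $R$ as in Lemma \ref{lem.mass}. For some fixed $R'$, both $O_R(\gamma_k)$ and $\sigma O_R(l_k)$ lie in $O_{R'}(\gamma_k)$. This set shrinks to $\xi$, so its Euclidean diameter is $\lesssim e^{-|\gamma_k|}$ for large $k$. Since $\pi_\Phi(x,y)-a=x-\sigma y$, we obtain
\[ (\pi_\Phi)_*\mu_E\big(B(a,Ce^{-|\gamma_k|})\big)\ge\mu_E\big(O_R(\gamma_k)\times O_R(l_k)\big)\gtrsim e^{-n|\gamma_k|}. \]
Thus \eqref{eq.sing} fails at $(a,\Phi)$.
\end{proof}

This proves the first part of the main theorem.

\subsection{Schottky semigroups}

From here to the end of Section \ref{sec.erg} we assume that $\delta_\Gamma+\delta_L>n$. For a closed ball $D\subset\R^n$, let $\widehat D$ be the closure of its complement in $\Sp$. The following construction is a variant of those in \cite{BJ,Mercat}; we need it for the semigroup and its inverse at once.

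\begin{lemma}\label{lem.schottky}
Let $\Delta$ be $\Gamma$ or $L$, and $0<s<\delta_\Delta$. There are disjoint closed balls $D^+,D^-\subset\R^n$, a finite set $S\subset\Delta$ and $\tau>0$ with the following properties.
\begin{enumerate}
\item The balls $\gamma\widehat{D^-}$, $\gamma\in S$, are disjoint and lie in the interior of $D^+$. The balls $\gamma^{-1}\widehat{D^+}$ are disjoint and lie in the interior of $D^-$.
\item Each $\gamma\in S$ is $\frac12$-Lipschitz on $D^+$, and $\gamma^{-1}$ is $\frac12$-Lipschitz on $D^-$.
\item $|\gamma|\le\tau$ for $\gamma\in S$, and $\#S\ge e^{s\tau}$.
\item If $\Delta=\Gamma$, no hypersphere meets all the balls $\gamma\widehat{D^-}$, and none meets all the balls $\gamma^{-1}\widehat{D^+}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $s<s'<\delta_\Delta$. For a sequence $t_k\to\infty$ there are sets $S_k\subset\Delta$ of at least $e^{s't_k}$ elements with $|\gamma|=t_k+O(1)$. Along a subsequence, the distribution of $(\gamma o,\gamma^{-1}o)$, $\gamma\in S_k$, converges. Let $(\xi^+,\xi^-)\in\Lambda_\Delta^2$ be a point in the support of the limit. After multiplying $S_k$ on both sides by fixed elements, we may assume that $\xi^+$, $\xi^-$, $\infty$ are distinct. Let $D^\pm$ be small balls centred at $\xi^\pm$.

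By Lemma \ref{lem.shadow}, if $\gamma o$ and $\gamma^{-1}o$ are close enough to given interior points of $D^+$ and $D^-$, then
\begin{equation}\label{eq.pingpong}
\gamma\widehat{D^-}\subset O_R(\gamma),\qquad\gamma^{-1}\widehat{D^+}\subset O_R(\gamma^{-1})
\end{equation}
for a fixed $R$. These balls are then small and close to the given points, and property 2 holds.

If $\Delta=\Gamma$, choose $n+2$ limit points that lie on no hypersphere. Powers of suitable loxodromic elements move them to points $\xi_i^\pm\ne\xi^\pm$ in the interior of $D^\pm$. Pairs of loxodromic fixed points are dense in $\Lambda_\Gamma^2$, so there are $\gamma_i\in\Gamma$ with $\gamma_i^{\pm1}o$ as close to $\xi_i^\pm$ as we wish. We put these $n+2$ elements in $S$, which ensures property 4.

Now fix a neighbourhood of $(\xi^+,\xi^-)$ so small that the balls \eqref{eq.pingpong} of its elements miss those of the $\gamma_i$. It contains a fixed proportion of $S_k$. If two of these elements have intersecting balls, \eqref{eq.pingpong} shows that $d(\gamma o,\tilde\gamma o)$ or $d(\gamma^{-1}o,\tilde\gamma^{-1}o)$ is bounded. So each element conflicts with a bounded number of others, and a fixed proportion of them have disjoint balls. We add these to $S$. Then $\#S\gtrsim e^{s't_k}$, and property 3 holds with $\tau=t_k+O(1)$ when $k$ is large.
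\end{proof}

A word $\alpha\in S^k$ is identified with the product of its letters and has weight $p_\alpha=(\#S)^{-k}$. Let $K\subset D^+$ be the attractor of $S$, and $\lambda$ the probability measure with $\lambda(\alpha K)=p_\alpha$. By properties 1 and 3,
\begin{equation}\label{eq.sep}
\text{the sets }\alpha K\ (\alpha\in S^k)\text{ are }\gtrsim e^{-k\tau}\text{ apart, and so are the sets }\alpha^{-1}\widehat{D^+}.
\end{equation}
Hence $\lambda$ is \emph{$s$-Frostman}: $\lambda(B(x,r))\lesssim r^s$.

Fix $x_0\in K$. For $\zeta\notin D^+$, let $J_\zeta$ be the element of $G$ with pole $\zeta$ such that $J_\zeta x_0=0$ and $J_\zeta'(x_0)=I$. It depends smoothly on $\zeta$, and every $h$ with pole $\zeta$ can be written
\begin{equation}\label{eq.normal}
h=h(x_0)+h'(x_0)J_\zeta .
\end{equation}
A non-empty word has its pole in $D^-$, so words have bounded distortion on $D^+$. The numbers $r_\alpha=|\alpha'(x_0)|$ therefore satisfy $r_{\alpha\beta}\asymp r_\alpha r_\beta$, and $c^k\le r_\alpha\le2^{-k}$ on $S^k$. For $r<1$, let $S(r)$ be the set of words with $r_\alpha\le r$ that have no proper prefix with this property. Then
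\[ r_\alpha\asymp r\ \text{ on }S(r),\qquad \lambda=\sum_{\alpha\in S(r)}p_\alpha\,\alpha_*\lambda. \]

Differentiating an inversion gives, for any $h\in G$ with pole $\zeta\ne x$,
\begin{equation}\label{eq.X}
h'(x)^{-1}h'(x+v)=\exp\big(X(v,u)+O(|v|^2)\big),\qquad u=\frac{x-\zeta}{|x-\zeta|^2},
\end{equation}
where $u=0$ if $\zeta=\infty$, and
\[ X(v,u)=-2\big(\langle u,v\rangle I+vu^T-uv^T\big). \]
The matrix $X(v,v)$ is scalar, and for $u\perp v$ the matrix $X(v,u)$ generates the rotations of the plane of $u$ and $v$. So the values of the bilinear map $X$ span the Lie algebra of $MA$, and for each $v\ne0$ the subspace $X(v,\R^n)$ generates it.

We now fix $s_1<\delta_\Gamma$ and $s_2<\delta_L$ with $s_1+s_2>n$, and apply Lemma \ref{lem.schottky} to both groups. The resulting objects carry the index $1$ for $\Gamma$ and $2$ for $L$; the base points are $x_0\in K_1$ and $y_0\in K_2$. Let $G_i$ be the open set of all $h\in G$ whose pole is outside $D_i^+$. Finally, fix $0<\kappa<\min\{1,(s_1+s_2-n)/2\}$.

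We shall need the following standard form of Marstrand's theorem.

\begin{lemma}\label{lem.sobolev}
Let $\omega_i$ be $s_i$-Frostman probability measures on $\R^n$, and $Q\subset MA$ a compact set. The Sobolev norms of $\nu_\Phi=(\pi_\Phi)_*(\omega_1\times\omega_2)$ satisfy
\[ \int_Q\|\nu_\Phi\|_{H^\kappa}^2\,\mathrm d\Phi\le C, \]
where $C$ depends on the measures only through their Frostman constants. The same holds with $\Phi x-y$ in place of $x-\Phi y$.
\end{lemma}
\begin{proof}
The Frostman bound gives $\int_{|\theta|\le R}|\widehat{\omega_i}|^2\lesssim R^{n-s_i}$ for $R\ge1$. The image of $\mathrm d\Phi|_Q$ under $\Phi\mapsto\Phi^T\theta$ has density $\lesssim|\theta|^{-n}$ and lives in a ball of radius $\lesssim|\theta|$. Hence $\int_Q|\widehat{\omega_2}(\Phi^T\theta)|^2\,\mathrm d\Phi\lesssim|\theta|^{-s_2}$, and
\[ \int_Q\int_{R\le|\theta|\le2R}|\widehat{\nu_\Phi}(\theta)|^2\,\mathrm d\theta\,\mathrm d\Phi\lesssim R^{n-s_1-s_2}. \]
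Multiply by $R^{2\kappa}$ and sum over dyadic $R$. The last assertion follows by exchanging the two measures.
\end{proof}

\subsection{The derivatives do not concentrate}

This subsection concerns $\Gamma$ only, and we omit the index $1$ from $S$, $K$, $\lambda$, $D^\pm$.

\begin{proposition}\label{prop.llt}
Let $\eps_k=\exp(-k^{1/3})$. Uniformly for $h$ in a compact subset of $G_1$, $x\in K$, $\Phi\in MA$ and $k\ge1$,
\[ \sum\big\{p_\alpha\ ;\ \alpha\in S^k,\ (h\alpha)'(x)\in B(\Phi,\eps_k)\big\}\lesssim\eps_k^{\,q}. \]
\end{proposition}

We work in the compact connected group $Z=MA/e^{\mathbf Z}$. Let $(\varrho,V)$ be an irreducible unitary representation of $Z$ with Casimir eigenvalue $b^2$. For an orthonormal basis $(Y_i)$ of the Lie algebra, this means that
\begin{equation}\label{eq.casimir}
\sum_i|\mathrm d\varrho(Y_i)z|^2=b^2|z|^2\qquad(z\in V).
\end{equation}
In particular $\varrho$ is $b$-Lipschitz. For $F:K\to V$, put
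\[ \mathcal P^kF(x)=\sum_{\alpha\in S^k}p_\alpha\,\varrho(\alpha'(x))^{-1}F(\alpha x). \]
By the chain rule these operators are the powers of $\mathcal P^1$. Choose $C_1$, independent of $\varrho$, such that $\varrho(h'(\cdot))^{-1}$ and all the maps $\varrho(\alpha'(\cdot))^{-1}$ are $C_1b/4$-Lipschitz on $D^+$. Let $\mathcal F$ be the set of $C_1b$-Lipschitz functions with $|F|\le1$. Then $\mathcal P^k\mathcal F\subset\mathcal F$, and for $k\ge2$ the functions in $\mathcal P^k\mathcal F$ are $C_1b/2$-Lipschitz.

The next lemma is the cancellation step of Dolgopyat's method \cite{Dol}; for frame flows see \cite{SW}.

\begin{lemma}\label{lem.dolg}
There is $c>0$ such that $\|\mathcal P^kF\|_\infty\lesssim\exp(-ck/\log b)$ whenever $b\ge2$ and $F\in\mathcal F$.
\end{lemma}
\begin{proof}
We claim that there are $k_0$ and $0<c_0<1$, independent of $\varrho$ and $F$, with
\begin{equation}\label{eq.gain}
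\int|\mathcal P^{k_0}F|\,\mathrm d\lambda\le1-c_0.
\end{equation}
Let $\eps>0$ be small; until they are fixed, implied constants do not depend on $\eps$ or $k_0$. Take $\beta\in S(\eps/b)$ and $x\in\beta K$. For $\alpha\in S^{k_0}$, put $F_\alpha(y)=\varrho(\alpha'(y))^{-1}F(\alpha y)$, and let $u_\alpha$ be the vector $u$ of \eqref{eq.X} for the map $\alpha$ at $x$. For $y\in\beta K$ we have $|y-x|\lesssim\eps/b$, and therefore
\[ F_\alpha(y)=F_\alpha(x)-\mathrm d\varrho\big(X(y-x,u_\alpha)\big)F_\alpha(x)+O(\eps^2+2^{-k_0}\eps). \]
Suppose that
\begin{equation}\label{eq.aligned}
|F_\alpha(y)|\ge\tfrac12\quad\text{and}\quad|F_\alpha(y)-F_{\tilde\alpha}(y)|\le\eps^2\qquad\text{for all }\alpha,\tilde\alpha\text{ and all }y\in\beta K.
\end{equation}
Let $z$ be one of the vectors $F_\alpha(x)$. Subtracting two expansions, we get
\begin{equation}\label{eq.small}
\big|\mathrm d\varrho\big(X(y-x,u_\alpha-u_{\tilde\alpha})\big)z\big|\lesssim\eps^2+2^{-k_0}\eps.
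\end{equation}

By \eqref{eq.normal}, $\beta K$ is a similar copy, with ratio $\asymp\eps/b$, of $J_\zeta K$ for some $\zeta\in D^-$. By property 4 and compactness, $J_\zeta K$ contains the vertices of an $n$-simplex whose volume is bounded below. The poles of the words $\alpha\in S^{k_0}$ meet every ball $\gamma^{-1}\widehat{D^+}$, and up to sign the $u_\alpha$ are their images under an inversion centred at $x$. For the same reasons, the $u_\alpha$ contain the vertices of such a simplex. So every unit vector of $\R^n$ is a linear combination, with boundedly many bounded coefficients, of the vectors $(b/\eps)(y-x)$, and also of the vectors $u_\alpha-u_{\tilde\alpha}$.

Since the values of $X$ span the Lie algebra, \eqref{eq.small} gives $|\mathrm d\varrho(Y_i)z|\lesssim b(\eps+2^{-k_0})$ for all $i$. We fix $\eps$ and $k_0$ so that this contradicts \eqref{eq.casimir}. Then \eqref{eq.aligned} is false. By uniform convexity of the unit ball, there is $y\in\beta K$ with $|\mathcal P^{k_0}F(y)|\le1-c_1$, where $c_1>0$ is a constant. As $\mathcal P^{k_0}F$ is $C_1b$-Lipschitz, its norm is at most $1-c_1/2$ on a cylinder that lies a bounded number of levels below $\beta K$. Summing over $\beta$ proves \eqref{eq.gain}.

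For every $x\in K$ and $k_1\ge2$,
\[ |\mathcal P^{k_1+k_0}F(x)|\le\sum_{\alpha\in S^{k_1}}p_\alpha|\mathcal P^{k_0}F(\alpha x)|\le1-c_0+O(2^{-k_1}b). \]
So $\mathcal P^{k_1+k_0}\mathcal F\subset(1-c_0/2)\mathcal F$ for some $k_1\lesssim\log b$. Iterating gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.llt}]
Let $\omega$ be the distribution of $(h\alpha)'(x)$ in $Z$, and $\eps=\eps_k$. For a unit vector $z$, the function $F=\varrho(h'(\cdot))^{-1}z$ belongs to $\mathcal F$, and the operator $\widehat\omega(\varrho)=\int\varrho^{-1}\,\mathrm d\omega$ sends $z$ to $\mathcal P^kF(x)$. So Lemma \ref{lem.dolg} bounds its norm.

The heat kernel $\mathsf h_t$ of $Z$ satisfies $\mathsf h_{\eps^2}\gtrsim\eps^{-q}$ on $B(e,\eps)$, and $\sum_\varrho(\dim\varrho)^2e^{-tb^2}=\mathsf h_t(e)\lesssim t^{-q/2}$ for $t\le1$. It is thus enough to bound
\[ \|\omega*\mathsf h_{\eps^2}\|_\infty\le\sum_\varrho(\dim\varrho)^2e^{-\eps^2b^2}\|\widehat\omega(\varrho)\|. \]
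There are finitely many terms with $b<2$. The terms with $2\le b\le\eps^{-2}$ contribute $\lesssim\exp(qk^{1/3}-ck^{2/3}/2)$. The others contribute $\lesssim\eps^{-q}\exp(-\eps^{-2}/2)$. All three contributions are bounded.
\end{proof}

\subsection{Every projection is absolutely continuous}

For $(h_1,h_2)\in G_1\times G_2$, let $\nu(h_1,h_2)$ be the image of $\lambda_1\times\lambda_2$ under $(x,y)\mapsto h_1x-h_2y$.

\begin{proposition}\label{prop.ac}
For every $(h_1,h_2)\in G_1\times G_2$ the measure $\nu(h_1,h_2)$ has a density, and this density depends continuously on $(h_1,h_2)$ in $L^1(\R^n)$.
\end{proposition}

The scheme of the proof, which exploits the scale invariance of the $L^1$ norm, is that of \cite{JS,ARW}.

\begin{proof}
Let $\chi$ be a smooth, radial, compactly supported probability density, and $\chi_r=r^{-n}\chi(\cdot/r)$. Put
\[ \osc(\nu,r)=\|\nu*(\chi_r-\chi_{r/e})\|_1. \]
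This quantity is convex in $\nu$. It is unchanged if we apply a similarity to $\nu$ and multiply $r$ by its ratio. It changes by $O(t/r)$ if the mass of $\nu$ is moved by at most $t$. We shall prove that
\begin{equation}\label{eq.osc}
\osc(\nu(h_1,h_2),e^{-m})\lesssim m^{-2}
\end{equation}
uniformly on compact subsets of $G_1\times G_2$. The continuous $L^1$-valued maps $(h_1,h_2)\mapsto\nu(h_1,h_2)*\chi_{e^{-m}}$ then converge locally uniformly, and the proposition follows.

Let $m$ be large, $\rho=m^{-3/\kappa}$ and $r=e^{-m}/\rho$. Decompose
\[ \nu(h_1,h_2)=\sum_{\gamma\in S_1(r)}\sum_{l\in S_2(r)}p_\gamma p_l\,\nu(h_1\gamma,h_2l). \]
Fix $l$. Let $\eta\in D_2^-$ be the pole of $h_2l$, and $\Psi=(h_2l)'(y_0)$. For $\zeta\in D_1^-$ and $\Phi\in MA$, put
\[ \psi(\zeta,\Phi)=\osc\big(\nu(\Phi J_\zeta,J_\eta),\,e^{-m}/|\Psi|\big), \]
and note that $e^{-m}/|\Psi|\asymp\rho$. By \eqref{eq.normal},
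\[ \osc(\nu(h_1\gamma,h_2l),e^{-m})=\psi(\zeta_\gamma,\Phi_\gamma), \]
where $\zeta_\gamma$ is the pole of $h_1\gamma$ and $\Phi_\gamma=\Psi^{-1}(h_1\gamma)'(x_0)$. The balls $B(\Phi_\gamma,1)$ lie in a fixed compact set $Q$. On $D_1^-\times Q$ the function $\psi$ is $O(1/\rho)$-Lipschitz. The measures involved have uniformly bounded support, so $\psi\lesssim\rho^\kappa\|\nu(\Phi J_\zeta,J_\eta)\|_{H^\kappa}$. By Lemma \ref{lem.sobolev},
\[ \int_Q\psi(\zeta,\Phi)\,\mathrm d\Phi\lesssim\rho^\kappa\qquad\text{for every }\zeta\in D_1^-. \]

The words of $S_1(r)$ have length between $2k$ and $O(m)$, for some integer $k\asymp m$. Write $\gamma=\alpha\beta$ with $\alpha\in S_1^k$, and fix $\beta$. The poles $\zeta_{\alpha\beta}$ all lie in $\beta^{-1}D_1^-$, so they are within $O(2^{-k})$ of a single point $\zeta$. Consequently
\[ \psi(\zeta_{\alpha\beta},\Phi_{\alpha\beta})\lesssim\eps_k^{-q}\int_{B(\Phi_{\alpha\beta},\eps_k)}\psi(\zeta,\Phi)\,\mathrm d\Phi+\frac{\eps_k}\rho. \]
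Moreover $\Phi_{\alpha\beta}=\Psi^{-1}\,(h_1\alpha)'(\beta x_0)\,\beta'(x_0)$, and the metric of $MA$ is bi-invariant. Proposition \ref{prop.llt} therefore gives
\[ \sum_{\alpha\,;\ \alpha\beta\in S_1(r)}p_\alpha\,\psi(\zeta_{\alpha\beta},\Phi_{\alpha\beta})\lesssim\rho^\kappa+\frac{\eps_k}\rho\lesssim m^{-3}. \]
The words $\beta$ have $O(m)$ possible lengths, so their total weight is $O(m)$. Summing over $\beta$ and $l$ proves \eqref{eq.osc}.
\end{proof}

\subsection{A zero-one law}

Given $x\in K_1$, $y\in K_2$, $\xi\in\widehat{D_1^+}$, $\eta\in\widehat{D_2^+}$ and $\Phi\in MA$, there is a unique $g\in G$ such that
\[ gy=x,\qquad g\eta=\xi,\qquad g'(y)=\Phi. \]
We denote it by $[x,y,\xi,\eta,\Phi]$; it depends continuously on the parameters. For words $\gamma$ in $S_1$ and $l$ in $S_2$, possibly empty,
\begin{equation}\label{eq.shift}
\gamma^{-1}[\gamma x,ly,\xi,\eta,\Phi]\,l=[x,y,\gamma^{-1}\xi,l^{-1}\eta,\gamma'(x)^{-1}\Phi\,l'(y)].
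\end{equation}
We call an invariant Borel set \emph{full} if it contains $[x,y,\xi,\eta,\Phi]$ for almost all parameters, with respect to $\lambda_1\times\lambda_2$, the spherical measure in $\xi$ and $\eta$, and $\mathrm d\Phi$.

\begin{proposition}\label{prop.01}
If $\Omega\subset G$ is an invariant Borel set, then either $\Omega$ or its complement is full.
\end{proposition}

The proof is a Hopf argument, and the next lemma is what allows us to use Lusin's theorem in it. Marstrand's theorem and the maximal inequality are combined for a related purpose in \cite{MS}.

\begin{lemma}\label{lem.two}
Let $\omega_i$ be $s_i$-Frostman probability measures on $D_i^-$, and $Q\subset MA$ a compact set. Let $\mathfrak m$ be the image of $\lambda_1\times\lambda_2\times\omega_1\times\omega_2\times\mathrm d\Phi|_Q$ under the bracket map. Then
\[ \mathfrak m(A)\le C\,\Haar(A)^{1/3} \]
for every Borel set $A\subset G$, where $C$ depends on the $\omega_i$ only through their Frostman constants.
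\end{lemma}
\begin{proof}
Put
\[ \Theta^+(g)=\sup_{r>0}\,r^{-n}(\lambda_1\times\lambda_2)\{(x,y)\ ;\ |x-gy|\le r\}, \]
and define $\Theta^-$ in the same way from $\omega_1\times\omega_2$.

Fix $\xi$ and $\eta$. For $g=[x,y,\xi,\eta,\Phi]$, the map $J_\xi gJ_\eta^{-1}$ is the similarity $z\mapsto a+\Psi z$, where
\[ \Psi=J_\xi'(x)\,\Phi\,J_\eta'(y)^{-1},\qquad a=J_\xi x-\Psi J_\eta y. \]
The distribution of $(\Psi,a)$ is dominated by $\mathrm d\Psi|_{Q'}\,\mathrm d\nu_\Psi(a)$, where $Q'$ is a fixed compact set and $\nu_\Psi=\nu(J_\xi,\Psi J_\eta)$. Since $J_\xi$ is uniformly Lipschitz near $D_1^+$, we have $\Theta^+(g)\lesssim1+\nu_\Psi^*(a)$, where $\nu_\Psi^*$ is the Hardy--Littlewood maximal function. The maximal inequality and Lemma \ref{lem.sobolev} give
\[ \int_{Q'}\int\nu_\Psi^*\,\mathrm d\nu_\Psi\,\mathrm d\Psi\lesssim\int_{Q'}\|\nu_\Psi\|_2^2\,\mathrm d\Psi\lesssim1. \]
Thus $\int\Theta^+\,\mathrm d\mathfrak m\lesssim1$.

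For fixed $x,y,\xi,\eta$, the elements $g$ form a set $g_1MAg_2$, on which the parametrizations by $g'(y)$ and by $g'(\eta)$ induce the same Haar measure. We may therefore exchange the roles of $(x,y)$ and $(\xi,\eta)$, and obtain $\int\Theta^-\,\mathrm d\mathfrak m\lesssim1$.

Let $g$ be in the support of $\mathfrak m$ and let $r$ be small. If $[x,y,\xi,\eta,\Phi]\in B(g,r)$, then $|x-gy|$, $|\xi-g\eta|$ and $d(\Phi,g'(y))$ are all $\lesssim r$. So
\[ \mathfrak m(B(g,r))\lesssim\Theta^+(g)\,\Theta^-(g)\,r^{2n+q}. \]
As $2n+q=\dim G$, the restriction of $\mathfrak m$ to the set where $\Theta^\pm\le t$ is $\lesssim t^2\Haar$. Hence $\mathfrak m(A)\lesssim t^{-1}+t^2\Haar(A)$ for every $t>0$, and it remains to optimize in $t$.
\end{proof}

\begin{lemma}\label{lem.back}
Let $i\in\{1,2\}$. Choose $\gamma\in S_i(r)$ with probability $p_\gamma$, and independently choose $\xi$ uniformly in $\widehat{D_i^+}$. The distribution of $\gamma^{-1}\xi$ is $s_i$-Frostman, with a constant independent of $r$.
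\end{lemma}
\begin{proof}
We omit the index $i$. Let $B$ be a ball of small radius $\rho$. By \eqref{eq.sep} there is $j$, with $e^{-j\tau}\asymp\rho$, such that for each $k\le j$ the ball $B$ meets at most one of the sets $\alpha^{-1}\widehat{D^+}$, $\alpha\in S^k$.

The words of length at least $j$ that contribute to the mass of $B$ all end with the same $\beta\in S^j$. They have the form $\alpha\beta$ with $r_\alpha\asymp r/r_\beta$. An infinite word has a bounded number of prefixes $\alpha$ of this size, so their total weight is $\lesssim p_\beta\lesssim\rho^s$.

For each $k<j$, at most one word of length $k$ contributes, and it contributes $\lesssim e^{-sk\tau}(e^{k\tau}\rho)^n$. Since $s<n$, these terms add up to $O(\rho^s)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.01}]
Let $f$ be the indicator function of $\Omega$.

\emph{Step 1: $f([x,y,\xi,\eta,\Phi])$ does not depend on $(\xi,\eta)$, up to a null set.} Choose independently $(x,y)$ with distribution $\lambda_1\times\lambda_2$, two uniform pairs $(\xi,\eta)$ and $(\tilde\xi,\tilde\eta)$, and $\Phi$ uniformly in a ball of $MA$. Let $g$ and $\tilde g$ be the two corresponding brackets. Write $x=\gamma x'$ and $y=ly'$ with $\gamma\in S_1(r)$ and $l\in S_2(r)$. The pair $(x',y')$ has distribution $\lambda_1\times\lambda_2$ and is independent of $(\gamma,l)$.

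By \eqref{eq.shift}, the elements $g_r=\gamma^{-1}gl$ and $\tilde g_r=\gamma^{-1}\tilde gl$ stay in a fixed compact set. Their distance tends uniformly to $0$ with $r$, because the sets $\gamma^{-1}\widehat{D_1^+}$ and $l^{-1}\widehat{D_2^+}$ shrink. Given all the other variables, their last parameter is uniform in a translate of the chosen ball, which lies in a fixed compact set. By Lemmas \ref{lem.back} and \ref{lem.two}, each of $g_r,\tilde g_r$ belongs to a given set $A$ with probability $\lesssim\Haar(A)^{1/3}$, uniformly in $r$.

By Lusin's theorem, $f$ is uniformly continuous on our compact set once a set $A$ of arbitrarily small measure is removed. Since $f(g)=f(g_r)$ and $f(\tilde g)=f(\tilde g_r)$, letting $r\to0$ shows that $f(g)=f(\tilde g)$ almost surely. The ball was arbitrary, so $f([x,y,\xi,\eta,\Phi])=F(x,y,\Phi)$ almost everywhere, for some Borel function $F$. By \eqref{eq.shift}, for all words $\gamma$ and $l$,
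\begin{equation}\label{eq.F}
F\big(\gamma x,ly,\gamma'(x)\Phi\,l'(y)^{-1}\big)=F(x,y,\Phi)\quad\text{almost everywhere.}
\end{equation}

\emph{Step 2: $F$ does not depend on $\Phi$.} This is a holonomy argument in the spirit of \cite{GR}. Fix a typical $y$ and a smooth compactly supported function $\varphi$ on $MA$. Put
\[ F_x(\Phi)=\int F(x,y,\Phi\Psi)\varphi(\Psi)\,\mathrm d\Psi. \]
These functions are uniformly bounded and uniformly Lipschitz, so they lie in a compact metrizable space for locally uniform convergence. By martingale convergence, $\lambda_1$-almost every $x_*$ has the following property: if $\alpha_k$ is the prefix of length $k$ of its code, then $F_{\alpha_kx}\to F_{x_*}$ in probability, where $x$ has distribution $\lambda_1$. Fix such an $x_*$.

Pass to a subsequence along which this convergence is almost sure and, by \eqref{eq.normal}, the maps $(\alpha_k-\alpha_kx_0)/r_{\alpha_k}$ converge to some $h\in G$ with pole $\zeta\in D_1^-$. For $\beta\in S_1$ and almost every $x$, \eqref{eq.F} gives
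\[ F_{\alpha_k\beta x}\big((\alpha_k\beta)'(x)\,\alpha_k'(x)^{-1}\Phi\big)=F_{\alpha_kx}(\Phi)\qquad\text{for all }\Phi. \]
In the limit, the closed group $H=\{\Psi\in MA\ ;\ F_{x_*}(\Psi\,\cdot\,)=F_{x_*}\}$ contains
\[ (h\beta)'(x)\,h'(x)^{-1}=(h\beta h^{-1})'(hx) \]
for almost every $x$, hence for every $x\in K_1$.

Fix $x\in K_1$. Since $K_1$ is perfect, there are points $x_j\to x$ of $K_1$ such that the direction of $hx_j-hx$ converges to a unit vector $v$. By \eqref{eq.X}, the Lie algebra of $H$ contains $X(v,u_\beta)$, where $u_\beta$ is the vector $u$ for the map $h\beta h^{-1}$ at $hx$. The vectors $u_\beta$ are the images of the points $\beta^{-1}\zeta$ under one conformal map of the sphere, which sends $x$ to $\infty$. By property 4 of Lemma \ref{lem.schottky} they span $\R^n$. So the Lie algebra of $H$ contains $X(v,\R^n)$, and $H=MA$. Thus $F_{x_*}$ is constant. Letting $\varphi$ run through an approximate identity completes this step.

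Finally, by \eqref{eq.F}, the function $F(x,y)$ is unchanged when finitely many letters are altered in the codes of $x$ and $y$. By Kolmogorov's zero-one law it is constant.
\end{proof}

\subsection{Ergodicity of the conservative part}\label{sec.erg}

We now put Propositions \ref{prop.ac} and \ref{prop.01} together.

\begin{lemma}\label{lem.lines}
Let $\Omega$ be full and let $Q\subset G\times G$ be compact. There are $c,R>0$ such that, for almost every $(h_1,h_2)\in Q$, the set
\[ \{a\in\R^n\ ;\ |a|\le R,\ h_1^{-1}n_ah_2\in\Omega\} \]
has Lebesgue measure at least $c$.
\end{lemma}
\begin{proof}
The statement is local in $(h_1,h_2)$, and the set does not change if we replace $(h_1,h_2)$ by $(h_1\gamma,h_2l)$. The balls $\gamma D_1^+$, $\gamma\in S_1$, are disjoint, so one of them misses the pole of $h_1$; then $h_1\gamma\in G_1$. The same applies to $h_2$. We may therefore assume that $Q\subset G_1\times G_2$.

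For $x\in K_1$, $y\in K_2$ and $a=h_1x-h_2y$,
\[ h_1^{-1}n_ah_2=[x,y,h_1^{-1}\infty,h_2^{-1}\infty,h_1'(x)^{-1}h_2'(y)]. \]
For fixed $(x,y)$, the map sending $(h_1,h_2)$ to the last three parameters is a submersion, so it pulls null sets back to null sets. By Fubini's theorem, for almost every $(h_1,h_2)$ we have $h_1^{-1}n_ah_2\in\Omega$ for $\nu(h_1,h_2)$-almost every $a$. On $Q$ these measures are supported in a fixed ball. By Proposition \ref{prop.ac} their densities form a compact subset of $L^1$, so they are uniformly integrable. A set that carries one of them thus has Lebesgue measure bounded below.
\end{proof}

\begin{proposition}\label{prop.density}
A full set $\Omega$ has positive upper Lebesgue density at every point of $\tCon$. In particular it contains almost every point of $\tCon$.
\end{proposition}
\begin{proof}
Let $g\in\tCon$, with $g_k=\gamma_k^{-1}gl_k$ bounded and $l_k\to\infty$. Write a Cartan decomposition $l_k=u_ka_kv_k$, where $u_k,v_k$ lie in a maximal compact subgroup and $a_k$ is the dilation of ratio $r_k\to0$. For $w_1,w_2\in B(e,r_k)\subset G$, put
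\[ h_1=(a_k^{-1}w_1a_k)\,v_kg_k^{-1},\qquad h_2=(a_k^{-1}w_2a_k)\,v_k. \]
Since $\|\operatorname{Ad}a_k^{-1}\|\lesssim1/r_k$, the pair $(h_1,h_2)$ stays in a compact set $Q$ that does not depend on $k$. Let $c$ and $R$ be given by Lemma \ref{lem.lines}. For $|a|\le R$, the element
\[ \tilde g=g\,u_k\,w_1^{-1}n_{r_ka}w_2\,u_k^{-1} \]
lies within $O(r_k)$ of $g$, and $\gamma_k^{-1}\tilde gl_k=h_1^{-1}n_ah_2$.

Choose $w_1$, $w_2$ and $a$ independently and uniformly. By Lemma \ref{lem.lines} and invariance, the probability that $\tilde g\in\Omega$ is bounded below. Conditioning on $w_1$ and $a$, we see that the distribution of $\tilde g$ has density at most $1/\Haar(B(e,r_k))$. Hence
\[ \Haar\big(\Omega\cap B(g,Cr_k)\big)\gtrsim\Haar(B(e,r_k)). \]
This proves the first assertion. The second follows because $\Omega$ has density $0$ at almost every point outside $\Omega$.
\end{proof}

\begin{corollary}
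If $\delta_\Gamma+\delta_L>n$, then $\Con$ has positive measure and $L$ is ergodic on $\Con$.
\end{corollary}
\begin{proof}
Every bracket $g=[x,y,\xi,\eta,\Phi]$ belongs to $\tCon$. Indeed, if $\gamma\in S_1(r)$ and $l\in S_2(r)$ are prefixes of the codes of $x$ and $y$, then $\gamma^{-1}gl$ stays bounded as $r\to0$, by \eqref{eq.shift}. So $\tCon$ is full. By Lemma \ref{lem.lines} and Fubini's theorem it is not null.

If $\Omega$ is an invariant Borel set, then $\Omega$ or its complement is full by Proposition \ref{prop.01}. That set contains almost all of $\tCon$ by Proposition \ref{prop.density}.
\end{proof}

Together with Lemma \ref{lem.BC} and Proposition \ref{prop.crit}, this completes the proof of the main theorem.

\subsection{Planes, limit sets and covers}\label{sec.cor}

We return to the standing hypotheses and record three consequences. The first is the main theorem for $L=\SO^o(1,k)$.

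\begin{corollary}
Let $2\le k\le n$. Almost every totally geodesic immersion $\Hr^k\to\Gamma\backslash\Hr^{n+1}$ is proper if and only if $\delta_\Gamma\le n+1-k$. Otherwise, $\Gamma$ is ergodic on the set of $k$-planes of $\Hr^{n+1}$ that do not project properly.
\end{corollary}

\begin{corollary}
Assume that $\Gamma$ and $L$ are convex-cocompact. The set of all $g\in G$ with $\Lambda_\Gamma\cap g\Lambda_L\ne\emptyset$ is null if $\delta_\Gamma+\delta_L\le n$. Otherwise it has positive measure, and $\Gamma\times L$ is ergodic on it.
\end{corollary}
\begin{proof}
This set is $\tCon$. If $g\in\tCon$, any accumulation point of the corresponding sequence $\gamma_ko$ lies in both limit sets. Conversely, a ray ending at a common limit point stays at bounded distance from both $\Gamma o$ and $gLo$.
\end{proof}

\begin{corollary}
Let $\Gamma$ be a non-trivial normal subgroup of a lattice of $G$. Then $L$ is ergodic on the whole of $\Gamma\backslash G$ if $\delta_\Gamma+\delta_L>n$, and totally dissipative otherwise. The same holds for almost every $\Gamma$, with respect to any conjugation-invariant probability measure on the Zariski-dense discrete subgroups of $G$.
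\end{corollary}
\begin{proof}
A non-trivial normal subgroup of a lattice is Zariski-dense, by the Borel density theorem, and its conjugates carry an invariant probability measure. So it suffices to prove the second statement.

The set $\mathcal A$ of all $\Gamma$ for which $e\in\tCon$ is Borel, and is invariant under conjugation by $L$. By Moore's theorem it is invariant under $G$ up to null sets. Now $g^{-1}\Gamma g\in\mathcal A$ if and only if $\Gamma g\in\Con$. By Fubini's theorem, for almost every $\Gamma$ the set $\Con$ is either null or of full measure. The main theorem decides which case occurs and gives ergodicity in the second.
\end{proof}

\end{document}
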